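# Undecidability of non-interactive simulation and of two-player repeated games

Claude

*Autonomous unpublished manuscript*

## Abstract

Two parties observe independent samples of a finite joint distribution $P$ and, without communicating, want to generate a target distribution $Q$. We prove that it is undecidable whether they can, either exactly or with vanishing error. This holds for one fixed rational source, with the target ranging over one line segment. As an application, the equilibrium payoff set of a finite two-player repeated game with private monitoring cannot be computed, even approximately.

## 1. Introduction

A *source* is a distribution $P$ of a pair $(X,Y)$ on finite alphabets. In a *protocol*, Alice sees $X_1,\dots,X_n$ and Bob sees $Y_1,\dots,Y_n$, where the pairs are independent samples of $P$. Each produces an output, possibly using private randomness. Let $\mathrm{Sim}(P)$ be the set of joint output laws, over all finite $n$. Its closure $\overline{\mathrm{Sim}}(P)$ is the set of *non-interactively simulable* laws [KA].

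**Previous work.** The problem goes back to Gács and Körner [GK] and Witsenhausen [W]. Ghazi, Kamath and Raghavendra [GKR, §1.2] describe the algorithmic decidability of $Q\in\overline{\mathrm{Sim}}(P)$ as a central question left open after Witsenhausen's work.

The known general algorithms solve a *gap* version: given $\varepsilon>0$, they distinguish targets achievable with error $\varepsilon$ from targets requiring error above $8\varepsilon$. This is due to Ghazi, Kamath and Sudan [GKS] for binary targets and to De, Mossel and Neeman [DMN] in general. The sample bounds were improved in [GKR], and a recent preprint gives polynomial bounds for each fixed source [PSC]. A cryptographically secure variant is also decidable [BMNP]. To my knowledge, the question without a gap has remained open. We answer it negatively.

Throughout, Turing machines run on empty input and accept, reject, or never halt.

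**Theorem 1.** There are a rational source $P$, an affine family of targets $(Q_\lambda)_{|\lambda|\le1/2}$ with rational coefficients, and a computable map $M\mapsto\lambda(M)\in\mathbb Q$ such that:

1. If $M$ accepts, a deterministic protocol generates $Q_{\lambda(M)}$ exactly.
2. If $M$ never halts, $Q_{\lambda(M)}\in\overline{\mathrm{Sim}}(P)$.
3. If $M$ rejects, $Q_{\lambda(M)}\notin\overline{\mathrm{Sim}}(P)$.

The accepting and rejecting machines are recursively inseparable. Hence membership in $\mathrm{Sim}(P)$ and membership in $\overline{\mathrm{Sim}}(P)$ are both undecidable.

The second problem is $\Pi^0_1$-complete: items 2 and 3 give hardness, and the gap algorithm enumerates the non-members. There is also no computable bound on the number of samples needed for exact simulation, since for fixed $n$ that problem is a sentence over the real field.

**Repeated games.** Consider two players with finite action sets who repeatedly play a fixed stage game. After each stage they receive private signals from finite sets, with a joint law determined by the actions. Each observes only their own actions and signals.

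For undiscounted games, Lehrer characterized the two-player *correlated* equilibrium payoffs [L], and Renault and Tomala characterized the *communication* equilibrium payoffs [RT1]; see the survey [RT2]. Sugaya proved a discounted folk theorem under conditions on the monitoring [S]. Undecidability of equilibrium problems was known for multiplayer games *with states* [UW, BMS]. We show that two players and no states suffice, with a constant payoff gap.

A *weighting* is a probability distribution on the stages, used to average expected payoffs. Discounting and finite-horizon averaging are examples.

**Theorem 2.** There are fixed finite action sets, a fixed rational monitoring structure, and rational stage payoffs computable from $M$ such that:

1. If $M$ accepts, some strategy profile has expected stage payoffs $(0,0)$ for finitely many stages and $(1,1)$ thereafter. It is a Nash equilibrium for every weighting, and a sequential equilibrium for every discount factor.
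2. If $M$ rejects, there is a constant $C_M$ such that, for every weighting and every $\varepsilon\ge0$, both payoffs of every $\varepsilon$-Nash equilibrium have absolute value at most $C_M\varepsilon$.

A *uniform equilibrium* has convergent average payoffs and, for every $\varepsilon>0$, is an $\varepsilon$-equilibrium for all sufficiently long horizons. In our games the set of uniform equilibrium payoffs contains $(1,1)$ in case 1 and equals $\{(0,0)\}$ in case 2. So no algorithm approximates it within sup-norm Hausdorff distance less than $1/2$. The same holds for the limit sets of discounted Nash and sequential equilibrium payoffs as the discount factor tends to $1$.

**Method.** The use of a recursively inseparable pair follows Dargaj and Simonsen [DS], who build on Nachbar and Zame [NZ]. Our construction also resembles that of [DS] in having tests whose weight vanishes but which must all be passed. In [DS] a strategy runs the tests. Here a finite distribution must force them.

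Each step of a computation is tested on an event of exponentially small probability. The main work is a rigidity theorem showing that no protocol can avoid these tests. Its proof uses a dictator argument in the style of [FKN], followed by bootstrapping in the spirit of [EKL]. Encoding correspondence problems by digit expansions is classical; see [D].

**Scope.** Our alphabets are large and our distributions have zeros, so the binary-target and full-support cases are not settled. The monitoring structure is non-generic, so Theorem 2 does not conflict with [S].

## 2. Analytic tools

We allow a protocol's independent *coordinates* to come from different sources. The *density* of a source is $D(x,y)=P(x,y)/(P(x)P(y))$, and its norms are taken under the product of the marginals. The *maximal correlation* is the norm of conditional expectation on mean-zero functions.

Let $0<\delta\le1/72$ and $\rho=1/9+\delta\le1/8$. A source is *admissible* if its maximal correlation is at most $\rho$, if $\|D-1\|_4\le1/2$, and if
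$$D(x,y)=1+\sigma\,\xi(x)\xi'(y)+R(x,y),\qquad |\sigma|\le\rho,\quad\|R\|_2\le\delta .$$
Here $\xi,\xi'$ have mean $0$ and variance $1$, and one of the following must hold.

- **Type T.** Both alphabets contain a symbol $0$. The events $X\ne0$ and $Y\ne0$ have probabilities within $\delta$ of $1/10$, and $\xi,\xi'$ are their standardized indicators.
- **Type H.** $|\xi|,|\xi'|\le2$.

In this section all coordinates are admissible. The variable $F$ and event $A$ belong to Alice, and $F'$ and $B$ belong to Bob.

**Correlation.** In the orthogonal (Efron–Stein) decomposition, components on different coordinate sets are uncorrelated. Components on the same set $S$ have correlation at most $\rho^{|S|}$, and private randomness contributes nothing. In particular [W],
$$|\mathrm{Cov}(F,F')|\le\rho\sqrt{\mathrm{Var}F\,\mathrm{Var}F'},\qquad
\mathbb E(F-F')^2\ge(1-\rho)(\mathrm{Var}F+\mathrm{Var}F').\tag{1}$$
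These inequalities hold for any sources, with $\rho$ replaced by their largest maximal correlation.

**Hypercontractivity.** We have
$$\Pr(A\cap B)\le\Pr(A)^{1/2}\Pr(B)^{3/4},\tag{2}$$
and the same with the players exchanged.

To prove this, let a function $f$ of one coordinate have mean $m$ and variance $s^2$. Write $\mathbb E[f(X)\mid Y]=m+h$. Then $\mathbb Eh=0$, and Cauchy–Schwarz gives $\|h\|_4\le s\|D-1\|_4\le s/2$. Therefore
$$\mathbb E(m+h)^4\le m^4+\tfrac32m^2s^2+\tfrac12|m|s^3+\tfrac1{16}s^4\le(m^2+s^2)^2 .$$
So conditional expectation is a contraction from $L^2$ to $L^4$. This tensorizes by Minkowski's inequality, and Hölder's inequality gives (2).

**Third moments.** Let $L=\sum_j\alpha_j\xi_j(X_j)$. Along any sequence in which $\|F\|_\infty$ and $\|\alpha\|_2$ stay bounded,
$$\|F-L\|_2\to0\quad\Longrightarrow\quad\mathbb EF^3-\sum_j\alpha_j^3\,\mathbb E\xi_j^3\to0.\tag{3}$$
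Indeed, $|\xi_j|\le4$, so $\mathbb EL^4$ is bounded by independence. Now apply Cauchy–Schwarz to $F^3-L^3=(F-L)(F^2+FL+L^2)$.

**Lemma 3.** The following holds for sufficiently small $\delta$. If $\Pr(A)$ and $\Pr(B)$ are within $\delta$ of $1/10$, and $\Pr(A\cap B)\le\delta$, then some type T coordinate $j$ satisfies
$$\Pr(X_j\ne0,\ A^c)\le10^{-9},\qquad\Pr(Y_j\ne0,\ B^c)\le10^{-9}.$$

*Proof.* Error terms tend to zero with $\delta$, uniformly over admissible sources and protocols. Let $F,F'$ be the standardized indicators of $A,B$. Then $\mathbb EFF'=-1/9+o(1)$ and $\mathbb EF^3=8/3+o(1)$.

Put $\alpha_j=\mathbb EF\xi_j(X_j)$, $\alpha'_j=\mathbb EF'\xi'_j(Y_j)$ and $S=\sum_j|\alpha_j\alpha'_j|\le1$. Separating components on one coordinate from the rest gives
$$|\mathbb EFF'|\le\rho S+\delta+\rho^2\sqrt{(1-\|\alpha\|_2^2)(1-\|\alpha'\|_2^2)}\le\rho S+\delta+\rho^2(1-S).$$
Hence $S$, $\|\alpha\|_2$ and $\|\alpha'\|_2$ all tend to $1$.

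By (3), some $j$ has $\alpha_j\mathbb E\xi_j^3\ge8/3-o(1)$. Type H has $|\mathbb E\xi_j^3|\le2$, while type T has $\mathbb E\xi_j^3=8/3+o(1)$. So $j$ has type T and $\alpha_j\to1$.

Likewise some $\alpha'_{j'}\to1$, and $S\to1$ forces $j'=j$. Thus $F-\xi_j(X_j)$ and $F'-\xi_j'(Y_j)$ tend to $0$ in $L^2$, which proves the lemma. ∎

Fix such a rational $\delta$. All further constants are also fixed rationals, independent of $M$.

## 3. Encoding computations

We adapt the standard reduction to Post's correspondence problem [P, Si]. Fix a deterministic universal machine with a one-way infinite tape, blank symbol $\sqcup$, and halting states $\mathsf{acc},\mathsf{rej}$. It never moves off the left end. Let $C_0$ be its initial configuration for simulating $M$. In a configuration, the state is written immediately before the scanned letter.

A *tile* is a pair of words $(g,h)$, marked *continuing* or *terminal*. There are two finite families.

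**Family 1** has the terminal tile $(\mathsf{acc}\,\#,\text{empty})$ and the following continuing tiles, where $s,s',s''$ are tape letters:

- the loader $(\triangleright^5,\triangleleft^6)$, using two new letters;
- the copy tiles $(s,s)$, and the separators $(\#,\#)$ and $(\#,\sqcup\#)$;
- $(\mathsf qs,\ s'\mathsf q')$ for each transition $(\mathsf q,s)\to(\mathsf q',s',\text{right})$;
- $(s''\mathsf qs,\ \mathsf q's''s')$ for each transition $(\mathsf q,s)\to(\mathsf q',s',\text{left})$;
- the erasers $(s\,\mathsf{acc},\mathsf{acc})$ and $(\mathsf{acc}\,s,\mathsf{acc})$.

We then *stretch* these words by repeating each state letter and each $\#$ five times. Stretching is injective on finite and infinite words.

**Family 2** has a continuing tile $(s,s)$ for every letter of the entire alphabet, without stretching, and the terminal tile $(\text{empty},\text{empty})$.

Every continuing tile has nonempty words and satisfies
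$$5\min(|g|,|h|)\ge4\max(|g|,|h|)+1.\tag{4}$$

A *list* from a family is either an infinite sequence of continuing tiles, or a finite sequence of continuing tiles followed by the terminal tile. Write $g(w),h(w)$ for the concatenations of the two components of a list $w$.

Give the $N$ letters the distinct digits $3,3^2,\dots,3^N$. For a rational $0<\eta<3^{-N}/4$, put
$$\mathrm{val}(u)=\sum_{n\ge1}\mathrm{digit}(u_n)\eta^n\in[0,1/2],$$
padding finite words with the digit $0$. For a list $w$ from family $c$, put
$$G(w)=(-1)^{c-1}\mathrm{val}(g(w)),\qquad H(w)=(-1)^{c-1}\mathrm{val}(h(w)).$$
Let $I$ be the stretched word $C_0\#$, let $r=|I|$, and define
$$\lambda(M)=\mathrm{val}(\triangleright^{5r}I)-\mathrm{val}(\triangleleft^{6r}).$$

**Lemma 4.** Consider the equations
$$G(w_1)+G(w_2)=\lambda(M),\qquad H(w_1)+H(w_2)=0,\tag{5}$$
where $w_c$ is a list from family $c$. They have a solution in finite lists if $M$ accepts, a solution if $M$ never halts, and no solution if $M$ rejects.

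*Proof.* Family 2 spells an arbitrary word in both components. So (5) is solvable exactly when some $w_1$ has $\mathrm{val}(g(w_1))-\mathrm{val}(h(w_1))=\lambda(M)$. If $w_1$ is finite, $w_2$ can be taken finite.

A series $\sum d_n\eta^n$ with integers $|d_n|\le2\cdot3^N$ vanishes only if all $d_n$ do. A nonzero difference of two elements of $\{0,3,\dots,3^N\}$ determines the ordered pair. The words $\triangleright^{5r}I$ and $\triangleleft^{6r}$ have equal length and differ at every position. The equation therefore says that
$$g(w_1)=\triangleright^{5r}IW,\qquad h(w_1)=\triangleleft^{6r}W$$
for some finite or infinite word $W$. Equivalently, $w_1$ consists of $r$ loaders followed by a list $w$ which, after unstretching, satisfies $g(w)=C_0\#\,h(w)$.

Such a list must first spell $C_0\#$ in its first component. A non-halting configuration followed by $\#$ can be spelled only by copy tiles, the appropriate transition tile, and a separator. The second components of those tiles spell the next configuration, up to trailing blanks, followed by $\#$. The equation forces the first component to spell that configuration next. By induction, the list follows the computation.

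No first component contains $\mathsf{rej}$, so a rejecting computation gives no solution. A non-halting computation gives an infinite solution, by appending a blank in every round. After an accepting computation, use the erasers to remove all tape letters, and finish with the terminal tile. ∎

## 4. The source

The source $P$ will be the product of one source for each tile and one *header* source. Protocols over $P$ are thus the same as protocols using finitely many coordinates from these component sources.

### 4.1 Tile sources

Choose $k\ge4$ and $2k$ distinct positive rationals $b^c_a$, for $c\in\{1,2\}$ and $a\in[k]$, such that
$$\sum_ab_a^c=1/10,\qquad b_a^c<\delta^4<1/80 .$$
The set of *labels* is $\Sigma=\{0\}\cup[k]\cup\{+,-\}$. The *compatible* pairs of nonzero labels are $(a,a)$ for $a\in[k]$, and the pairs $\{+,1\},\{+,2\},\{-,3\},\{-,4\}$ in either order. Every other pair of nonzero labels is a *conflict*.

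Let $\zeta>0$ be small. For a tile $(g,h)$ of family $c$, put
$$\gamma=(-1)^{c-1}\mathrm{val}(g),\qquad\gamma'=(-1)^{c-1}\mathrm{val}(h).$$
Put $(p,q,\omega)=(\eta^{|g|},\eta^{|h|},\zeta)$ if the tile is continuing, and $(p,q,\omega)=(0,0,0)$ otherwise. Its source has symbols $\Sigma\cup\{*\}$, omitting $*$ for terminal tiles, and these marginals:

| | $a\in[k]$ | $\pm$ | $*$ |
|---|---|---|---|
| Alice | $(1-p)b^c_a$ | $\eta(1-p\pm\gamma)$ | $p$ |
| Bob | $(1-q)b^c_a$ | $\eta(1-q\pm\gamma')$ | $q$ |

Each compatible pair has probability $(1-\omega)\zeta$, and $(*,*)$ has probability $\omega$. All other pairs of nonzero symbols have probability $0$. The marginals determine the entries involving $0$, which are positive for small $\zeta$.

These sources are admissible of type T, with maximal correlation *strictly* below $\rho$, when $\eta$ is small and $\zeta$ is then small enough. To see this, let $m,m'$ be the probabilities of $X\ne0$ and $Y\ne0$. Both tend to $1/10$ as $\eta\to0$. As $\zeta\to0$,
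$$D\longrightarrow1-\sqrt{\frac{mm'}{(1-m)(1-m')}}\ \xi\otimes\xi'.$$
At $m=m'=1/10$, the subtracted term has $L^2$ norm $1/9$ and $L^4$ norm $\sqrt{73}/27<1/2$. We fix $\eta$ in Section 5, and $\zeta$ last.

**List protocols.** Given a list $w$ from family $c$, take an independent sample for each entry. Each player outputs their first symbol other than $*$. For an infinite list this terminates almost surely, and finite truncations approximate it.

If the players stop at different entries, the one who stops first outputs $0$. The telescoping identity $\sum_n(1-p_n)\prod_{i<n}p_i=1$, and its versions for $q$ and $\omega$, therefore show that the output law is $N_c(G(w),H(w))$, defined as follows.

For $|G|,|H|\le1/2$, the law $N_c(G,H)$ on $\Sigma^2$ has:

- probability $\zeta$ on each compatible pair and $0$ on each conflict;
- marginal probability $b_a^c$ of $a\in[k]$, for both players;
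- marginal probability of $\pm$ equal to $\eta(1\pm G)$ for Alice and $\eta(1\pm H)$ for Bob.

These data determine a distribution when $\zeta$ is small.

### 4.2 The header

The header has eight *rare* symbols: the vertices $1,2,3,4$ of a four-cycle and its four sides. It also has two *bulk* symbols. Both marginals give probability $\theta$ to each rare symbol and $(1-8\theta)/2$ to each bulk symbol.

Let $\chi$ equal $0$ on vertices, take the values $0.2,\,0.3,\,0.4,\,-0.9$ on the four sides, and take the values $\pm1$ on the bulk symbols. Put $\xi=\chi/\|\chi\|_2$. Then $\mathbb E\xi=0$ and $\mathbb E\xi^3\ne0$.

For rare $x$, let $\varphi_x$ be $1$ at $x$ and $0$ at the other rare symbols. Choose its two bulk values so that $\mathbb E\varphi_x=\mathbb E\varphi_x\xi=0$. These values are rational, are $O(\theta)$, and depend on $x$ only through $\chi(x)$.

For rare $x,y$, let $D^0(x,y)=0$ if they are distinct vertices, or a vertex and a side not containing it. Otherwise let $D^0(x,y)=1$. Define
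$$D=1+\rho\,\xi\otimes\xi+R,\qquad
R=\sum_{x,y\text{ rare}}\bigl(D^0(x,y)-1-\rho\xi(x)\xi(y)\bigr)\,\varphi_x\otimes\varphi_y .$$
Then $D=D^0$ on pairs of rare symbols. The kernel $R$ is bounded there, is $O(\theta)$ elsewhere, and annihilates $1$ and $\xi$.

For small rational $\theta$, this is therefore the density of a symmetric rational admissible source of type H. Its conditional expectation operator has eigenvalue $\rho$ on $\xi$, and its other nontrivial singular values are at most $\delta$.

We also have
$$\sum_{v=1}^4(-1)^vD(v,y)=0\qquad\text{for every non-vertex }y.\tag{6}$$
A side has one odd and one even endpoint, which proves (6) for sides. For bulk $y$ the sum equals $\sum_v(-1)^v\varphi_v(y)$, and $\varphi_v(y)$ does not depend on $v$.

## 5. Rigidity

A *scheme* is a sequence of protocols over $P$, with outputs in $\Sigma$, whose conflict probability tends to $0$. Probabilities attached to a scheme always mean limits. We pass to subsequences so that the finitely many quantities under discussion converge. A chosen coordinate $j$ may vary along the sequence, but its component source is fixed.

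Write $t_a,s_a$ for the probabilities that Alice and Bob output $a$. A scheme is *$c$-balanced* if $t_a=s_a=b^c_a$ for all $a\in[k]$.

We use two observations repeatedly. First, if $(x,y)$ has positive probability at coordinate $j$, then fixing $(X_j,Y_j)=(x,y)$ gives another scheme. In it, Alice's marginal depends only on $x$ and Bob's only on $y$. Second, applying (2) to $A$ and $B^c$ shows that, in the limit,
$$\Pr(A\cap B)=0\quad\Longrightarrow\quad\Pr(A)\le(1-\Pr(B))^{3/2}.\tag{7}$$

**Proposition 5.** If $\eta$ is small enough, then for every $c$-balanced scheme there is a list $w$ from family $c$ with
$$t_\pm\le\eta(1\pm G(w)),\qquad s_\pm\le\eta(1\pm H(w)).$$

Fix $c$ and write $b=b^c$. Define the *deficit* and *excess* of any scheme by
$$\Delta=\max_{a\in[k]}\max(b_a-t_a,\ b_a-s_a,\ 0),\qquad
E=\max_{a\in[k]}\max(t_a-b_a,\ s_a-b_a,\ 0).$$
The *loss* $\ell$ at a tile coordinate $j$ is the maximum, over both players and $a\in[k]$, of the conditional probability that the player fails to output $a$ on seeing $a$ at $j$.

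**Lemma 6.** For every $\varepsilon>0$ there are $\kappa,\eta_0>0$, independent of $\zeta$, with the following property. If $\eta\le\eta_0$, every scheme with $\Delta\le\kappa$ has loss at most $\varepsilon$ at some tile coordinate of family $c$.

*Proof.* Replace the outputs $\pm$ by $0$. Using private coins, also replace some outputs $a\in[k]$ by $0$, so that their probabilities become $\min(t_a,b_a)$ and $\min(s_a,b_a)$. This can only increase the loss, so it suffices to treat the modified scheme.

Let $A,B$ be the events of nonzero output. Their probabilities lie in $[1/10-k\Delta,\,1/10]$. By (2),
$$\Pr(A\cap B)\le\sum_ab_a^{5/4}<\delta.$$
If $k\Delta<\delta$, Lemma 3 supplies a tile coordinate $j$. Let $b'$ be the weight vector of its family. For $z\in[k]$, put
$$u_z=\Pr(A^c\mid X_j=z)+\Pr(B^c\mid Y_j=z),\qquad u=10\sum_zb'_zu_z .$$
Since $p,q\le1/2$, Lemma 3 gives $u\le4\cdot10^{-8}$.

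*Each symbol has a dominant label.* Fix $(X_j,Y_j)=(z,z)$, and let $\alpha_a,\beta_a$ be the conditional output probabilities. By (2) and Cauchy–Schwarz,
$$1-u_z\le\sum_{a\in[k]}\alpha_a^{1/2}\beta_a^{3/4}\le\max_{a\in[k]}\beta_a^{1/4}.$$
So Bob outputs some $\pi(z)\in[k]$ with probability at least $1-4u_z$. Since there are no conflicts, each player outputs $\pi(z)$ with probability at least $1-5u_z$.

*Improving the error.* The symbols with $u_z\le2u$ have total $b'$-weight at least $1/20$. They cannot all have the same $\pi(z)$, since Bob would then output that label with probability at least $1/80$. Choose two of them with different dominant labels.

Every nonzero output conflicts with at least one of these two labels. All pairs $(0,z)$ have positive probability, so (7) gives
$$\Pr(A\mid X_j=0)\le2(10u)^{3/2}.$$
The symbols $+,-,*$ have total probability at most $3\eta$. Hence
$$\tfrac1{10}-k\Delta\le\Pr(A)\le\tfrac1{10}-\sum_zb'_z\Pr(A^c\mid X_j=z)+3\eta+2(10u)^{3/2}.$$
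Adding Bob's version gives
$$u/10\le2k\Delta+6\eta+4(10u)^{3/2}.$$
The last term is at most $u/20$, because $u\le4\cdot10^{-8}$. Thus $u\le40k\Delta+120\eta$.

*Identifying the labels.* As $\Delta,\eta\to0$, every $u_z$ tends to $0$, uniformly over schemes. Computing Bob's probability of $a$ gives
$$b_a=\sum_{z:\pi(z)=a}b'_z+o(1).$$
There are finitely many such sums, so equality holds once $\Delta$ and $\eta$ are small enough. Then $\pi$ is onto, hence bijective. All $2k$ weights are distinct, so $b'=b$ and $\pi$ is the identity. The loss is at most $5\max_zu_z$, which tends to $0$. ∎

*Proof of Proposition 5.* Put $C=4/\min_{c,a}b_a^c$. Apply Lemma 6, for both families, with $\varepsilon=(3C)^{-2}$. We may assume $\kappa\le1$. Fix $\eta\le\min(\eta_0,1/4)$ satisfying the earlier smallness requirements and
$$\bigl(3\kappa+(3C)^{3/2}\bigr)\eta^{1/4}\le\kappa.\tag{8}$$

*Step 1: a recursion.* Take a scheme with $\Delta\le\kappa$ and the coordinate $j$ from Lemma 6. If its tile is continuing, fixing $(X_j,Y_j)=(*,*)$ gives the *residual scheme*. Mark its quantities with a star, and put $e=\max(p,q)E^*$. If the tile is terminal, put $e=0$ and omit starred terms.

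Let $a\in[k]$. Every symbol $x\notin\{a,*\}$ occurs with positive probability opposite some $a'\in[k]\setminus\{a\}$. By (7), Alice outputs $a$ with probability at most $\ell^{3/2}$ given $X_j=x$. Therefore
$$t_a-b_a=p(t_a^*-b_a)-(1-p)b_a\ell_a+r_a,\qquad0\le r_a\le\ell^{3/2},$$
where $\ell_a$ is her probability of failing to output $a$ given $X_j=a$. Bob satisfies the same identity with $q$ in place of $p$.

For the player and label attaining the loss, this gives $2\ell/C\le\Delta+e+\ell^{3/2}$. Since $\ell^{1/2}\le1/(3C)$, we obtain the first inequality below. The other two follow directly from the identities.
$$\ell\le C(\Delta+e),\qquad E\le e+\ell^{3/2},\qquad\min(p,q)\Delta^*\le\Delta+\ell^{3/2}.\tag{9}$$

*Step 2: every excess costs a deficit.* Call a scheme *bad* if $E>0$ and $\Delta\le\kappa E^{5/4}$. We show that no scheme is bad.

A bad scheme has $\Delta\le\min(\kappa,E)$, so (9) applies. It gives $\ell^{3/2}\le(E+e)/3$ and then $E\le2e$. Thus the tile is continuing, and
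$$E^*\ge E/(2\eta)\ge2E .$$
Also $\Delta\le3\kappa e^{5/4}$ and $\ell\le3Ce$. By (4), $\max(p,q)^{5/4}/\min(p,q)\le\eta^{1/4}$. Using $e\le1$, (8) and (9), we get
$$\Delta^*\le\frac{\bigl(3\kappa+(3C)^{3/2}\bigr)e^{5/4}}{\min(p,q)}\le\kappa(E^*)^{5/4}.\tag{10}$$
So the residual scheme is bad and has at least twice the excess. Iterating contradicts $E\le1$.

*Step 3: balanced schemes.* Suppose $\Delta=E=0$, so that $\ell\le Ce$. If the tile is terminal, then $\ell=0$. If it is continuing, estimate (10) again holds, so Step 2 forces $E^*=0$. Now (9) gives $\ell=0$ and $\Delta^*=0$. Thus the residual scheme is again $c$-balanced.

Since $\ell=0$, Alice can output $+$ only when $X_j\in\{+,*\}$. Indeed, on $a\in[k]$ she outputs $a$. The symbols $0$ and $-$ can occur opposite $3$, on which Bob surely outputs $3$, and this conflicts with $+$. The same reasoning applies to $-$ and to Bob. Hence
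$$t_\pm\le\eta(1-p\pm\gamma)+p\,t^*_\pm,\qquad s_\pm\le\eta(1-q\pm\gamma')+q\,s^*_\pm.$$
Repeat with the residual scheme, stopping if a terminal tile appears. The tiles found form a list $w$ from family $c$. The remainder after $n$ steps is at most $\eta^n$, so summing gives the proposition. ∎

Call $\lambda$ *feasible* if there are a $1$-balanced scheme and a $2$-balanced scheme whose marginals satisfy
$$t^1_\pm+t^2_\pm=\eta(2\pm\lambda),\qquad s^1_\pm+s^2_\pm=2\eta.\tag{11}$$

**Corollary 7.** If $M$ rejects, $\lambda(M)$ is not feasible.

*Proof.* Otherwise Proposition 5 gives lists with $2\pm\lambda(M)\le2\pm(G(w_1)+G(w_2))$ and $2\le2\pm(H(w_1)+H(w_2))$. Taking both signs yields (5), contrary to Lemma 4. ∎

## 6. The target and the proof of Theorem 1

The target must reveal the sums in (11) without revealing their individual terms. The header achieves this.

Put $c(v)=1$ for odd vertices and $c(v)=2$ for even vertices. Given $G_1,H_1,G_2,H_2\in[-1/2,1/2]$, consider the following experiment.

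1. Draw a header sample. Independently, for each vertex $v$, draw a pair of labels from $N_{c(v)}(G_{c(v)},H_{c(v)})$.
2. A player whose header symbol is not a vertex outputs that symbol.
3. A player whose header symbol is $v$ reads their label in the pair for $v$. They output $(v,a)$ if it is $a\in[k]$, and output the label alone if it is $0$, $+$ or $-$.

**The output law depends only on $G_1+G_2$ and $H_1+H_2$.** Changing $G$ in $N_c(G,H)$ only transfers mass between $(+,0)$ and $(-,0)$. So increasing $G_1$ and decreasing $G_2$ equally can affect only the cells $(\pm,0)$ and the cells $(\pm,y)$ with $y$ a non-vertex header symbol.

The changes in $(\pm,0)$ cancel, because each header pair $(v,v)$ has probability $\theta^2$ and distinct vertices never occur together. The changes in $(\pm,y)$ cancel by (6). The argument for $H$ is symmetric.

Define $Q_\lambda$ to be this law for $G_1=\lambda$ and $G_2=H_1=H_2=0$. It is affine in $\lambda$, with rational coefficients.

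**Items 1 and 2.** Take a solution of (5), and implement the experiment with four independent list protocols. Finite lists give an exact deterministic protocol. Infinite lists give vanishing error by truncation.

**Item 3.** By Corollary 7, it suffices to show that $Q_\lambda\in\overline{\mathrm{Sim}}(P)$ makes $\lambda$ feasible. Take protocols whose output laws converge to $Q_\lambda$.

Extend the header function $\xi$ by $0$ to outputs that are not header symbols. Let $F,F'$ be its values at the two outputs. Their joint law converges to that of $(\xi(X),\xi(Y))$ for a header sample. In particular, their means tend to $0$, their variances to $1$, and their covariance to $\rho$.

For header coordinates $j$, put $\alpha_j=\mathbb EF\xi(X_j)$ and $\alpha'_j=\mathbb EF'\xi(Y_j)$. Let $\rho'<\rho$ be the maximum of $\delta$, $\rho^2$ and the maximal correlations of the tile sources. The orthogonal decomposition gives
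$$\mathrm{Cov}(F,F')\le\rho\langle\alpha,\alpha'\rangle+\rho'\bigl(1-\langle\alpha,\alpha'\rangle\bigr)+o(1).$$
Hence $\langle\alpha,\alpha'\rangle\to1$. It follows that $\|\alpha\|_2\to1$ and $\|\alpha-\alpha'\|_2\to0$.

Since $\mathbb E\xi^3\ne0$, (3) gives $\sum_j\alpha_j^3\to1$. So some header coordinate $j$ has $\alpha_j,\alpha'_j\to1$, and $F-\xi(X_j)$ and $F'-\xi(Y_j)$ tend to $0$ in $L^2$.

The values of $\xi$ on non-vertices are distinct and nonzero. Thus, with probability tending to $1$, a player who sees a non-vertex at $j$ outputs it, and a player who sees a vertex outputs no header symbol.

Let $v'\ne v$ be vertices. Some side $y$ contains $v$ but not $v'$. The header pair $(v,y)$ has positive probability, whereas $Q_\lambda((v',a),y)=0$. So, given $X_j=v$, Alice outputs $(v',a)$ with vanishing probability. Her overall probability of $(v,a)$ tends to $\theta b_a^{c(v)}$. Her conditional probability of $(v,a)$ given $X_j=v$ therefore tends to $b_a^{c(v)}$. The same holds for Bob.

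Now fix $X_j=Y_j=v$, erase the vertex tags from the outputs, and replace any header symbol output by $0$. Since $Q_\lambda$ gives conflicting labels probability $0$, this is a $c(v)$-balanced scheme.

Finally, for the side $y=\{1,2\}$,
$$\theta^2(t^1_\pm+t^2_\pm)=Q_\lambda(\pm,y)=\theta^2\eta(2\pm\lambda),\qquad
\theta^2(s^1_\pm+s^2_\pm)=Q_\lambda(y,\pm)=2\theta^2\eta .$$
This is (11), and Theorem 1 follows. ∎

## 7. Repeated games: proof of Theorem 2

We enforce feasibility by letting each player bet against the other's marginals. A password makes such bets unprofitable for a player who has looked at the relevant samples.

### 7.1 The game

Put $\lambda=\lambda(M)$. Let $\Phi_A$ be the indexed family consisting of the following functions of $o=(o_1,o_2)\in\Sigma^2$, together with their negatives:
$$\mathbf 1[o_c=a]-b_a^c\quad(c\in\{1,2\},\ a\in[k]),\qquad
\tfrac12\bigl(\mathbf 1[o_1=\pm]+\mathbf 1[o_2=\pm]-\eta(2\pm\lambda)\bigr).$$
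Define $\Phi_B$ in the same way with $0$ in place of $\lambda$. All these functions are bounded by $1$ in absolute value. Their expectations vanish exactly when the balance conditions and (11) hold.

An action consists of a *mode*, either *sample* or *key*, and a *move*.

**Signals.** At each stage, Nature independently draws $(X,Y)\sim P$, uniform signs $(X',Y')$ with $\mathbb EX'Y'=1/2$, and two uniform bits $K^A,K^B$.

Alice always sees $X'$ and $K^A$. She also sees $X$ in sample mode, or $K^B$ in key mode. Bob always sees $Y'$ and $K^B$, and also sees $Y$ in sample mode or $K^A$ in key mode.

**Moves.** Alice's moves are as follows, and Bob's are symmetric.

- *Quit.*
- An *honest move*: a password bit and a role $i_A\in\{+1,-1\}$. Role $+1$ (*work*) comes with an output $o^A\in\Sigma^2$. Role $-1$ (*audit*) comes with a guess of Bob's password.
- A *role bet* $s\in\{+1,-1\}$.
- An *output bet* $(\phi,r)\in\Phi_B\times\{0,1\}$.

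When both are honest, Alice *errs* if she audits and guesses wrongly, or if both work and their outputs conflict in either component.

**Payoffs.** Put $v_A=0$ if Alice quits. Put $v_A=-2$ if she does not quit and Bob is not honest. In the remaining cases Bob is honest, and:

| Alice's move | $v_A$ |
|---|---|
| honest | $i_Ai_B-\frac12-\mathbf 1[\text{Alice errs}]$ |
| role bet $s$ | $2(s\,i_B-\frac12)$ |
| output bet $(\phi,r)$ | $\mathbf 1[\text{Bob works}]\,\phi(o^B)-2\cdot\mathbf 1[r\ne\text{Bob's password}]$ |

Her stage payoff is $v_A+\mathbf 1[\text{Bob is honest}]$. Bob's is symmetric.

Neither player can affect the other's signals. So only $v_A$ and $v_B$ matter for deviations. Always quitting is an equilibrium with payoff $(0,0)$.

### 7.2 The accepting case

Take finite lists solving (5). Running their list protocols in parallel, on $n$ samples in total, produces no conflicts and gives every function in $\Phi_A$ and $\Phi_B$ mean zero.

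Both players quit in stages $1,\dots,n+1$. Their permanent roles are $i_A=X'_1$ and $i_B=Y'_1$. In stages $2,\dots,n+1$, a worker uses sample mode and an auditor uses key mode. At other stages both use sample mode.

From stage $n+2$ on, both play honestly. A player's password is the XOR of their own keys from stages $2,\dots,n+1$. A worker reports the protocol output, and an auditor reports the other's password. After deviating, a player quits forever.

No errors occur on the path of play. At every private history of Alice after stage 1, even following her own deviations, the conditional mean of $i_B$ is $X_1'/2$. So her prescribed move gives conditional expected $v_A=0$, and no honest move or role bet gives more.

Consider an output bet after stage $n+1$. If Alice used key mode throughout stages $2,\dots,n+1$, the samples determining Bob's output are independent of her history and his role. The first term of the bet then has mean $0$. Otherwise his password is uniform given her history, so the expected penalty is $1$. In neither case is the bet profitable.

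During the first $n+1$ stages, quitting is optimal. Thus at every history Alice's strategy attains the largest possible conditional expected $v_A$, namely $0$. The same holds for Bob.

The profile is therefore a Nash equilibrium for every weighting, with the claimed payoffs. Under vanishing trembles, each player continues to believe that the other has not deviated, because signal probabilities do not depend on the other's actions. So the profile is also a sequential equilibrium.

### 7.3 The rejecting case

A *one-shot profile* is a protocol whose outputs are moves and whose inputs are finite strings $(X,Y)$ from $P$ and $(X',Y')$ from the sign source. The combined source has maximal correlation $1/2$.

Call an outcome *irregular* unless both players quit, or both are honest and neither errs. Put
$$Z=\mathbf 1[\text{both honest}]\,(i_Ai_B-\tfrac12),\qquad a=\Pr(\text{both honest}).$$
Let $R_A\ge0$ be the largest expected $v_A$ that Alice can obtain by quitting or betting as a function of $X'$ alone. Define $R_B$ symmetrically, and put
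$$\mathrm{err}=\Pr(\text{irregular})+R_A+R_B .$$

**Lemma 8.** If $\lambda$ is not feasible, there is $\tau\in(0,1/8]$ such that every one-shot profile satisfies
$$\mathbb EZ+\tau a\le\mathrm{err}/\tau .$$

*Proof.* Let $\alpha=\Pr(\text{Alice is honest})$. Inequality (1), with correlation $1/2$, gives $\alpha(1-\alpha)\le2\,\mathrm{err}$. Also $a\le\alpha\le a+\mathrm{err}$.

It suffices to rule out a sequence of profiles with
$$\mathrm{err}\to0,\qquad a\ge1/2,\qquad\liminf\mathbb EZ\ge0.\tag{12}$$
For then there is $\tau\le1/8$ such that $\mathrm{err}\le\tau$ and $a\ge1/2$ imply $\mathbb EZ\le-\tau$. If $\mathrm{err}\le\tau$ and $a<1/2$, then $\alpha\le3/4$, so $\mathbb EZ+\tau a\le a\le8\,\mathrm{err}$. If $\mathrm{err}>\tau$, the claimed bound is trivial.

Suppose (12) holds. Then $a\to1$. Changing moves on events of vanishing probability, we may assume that both players are always honest.

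*Roles are determined by the signs.* Put $f=\mathbb E[i_A\mid X']$ and $g=\mathbb E[i_B\mid Y']$. Let $d=(1-\mathbb E|f|)+(1-\mathbb E|g|)$. Since $R_A\to0$, the role bets give
$$\mathbb E\bigl(|\mathbb E[i_B\mid X']|-\tfrac12\bigr)^+\to0,$$
and symmetrically for Bob. It follows that each role has probability at least $1/4-o(1)$ for each player, and that
$$\mathbb Efg\le\tfrac12\min(\mathbb E|f|,\mathbb E|g|)+o(1)\le\tfrac12-\tfrac d4+o(1).$$
Given $(X',Y')$, the profile is a protocol over $P$. So (1) yields
$$\mathbb Ei_Ai_B\le\mathbb Efg+\tfrac18\,\mathbb E\sqrt{(1-f^2)(1-g^2)}\le\tfrac12-\tfrac d4+\tfrac d8+o(1).$$
By (12), $d\to0$. Thus $i_A=\mathrm{sign}f$ and $i_B=\mathrm{sign}\,g$ with probability tending to $1$.

*The signs can be made private.* Reverse hypercontractivity [B, MORSS] states that for uniform sign strings with coordinatewise correlation $1/2$, and nonnegative functions $\psi,\psi'$,
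$$\mathbb E\,\psi(X')\psi'(Y')\ge\bigl(\mathbb E\sqrt\psi\bigr)^2\bigl(\mathbb E\sqrt{\psi'}\bigr)^2 .$$
For $[0,1]$-valued functions, the right side is at least $(\mathbb E\psi\,\mathbb E\psi')^2$.

Replace $X',Y'$ by independent uniform strings. Apply the inequality for fixed $(X,Y)$, and then apply Jensen's inequality. This shows that the new probability of each pair of moves is at most the square root of its old probability. So errors still have vanishing probability.

Each player's own joint law of inputs and move is unchanged. We now have protocols over $P$ in which the roles are determined, up to vanishing error, by private randomness.

*Passwords are almost constant.* Condition Alice's private randomness on $\mathrm{sign}f=-1$, an event of probability at least $1/4-o(1)$. Her guess then equals Bob's password with probability tending to $1$. By (1), the variance of his password tends to $0$.

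In the original profile, Alice may make any output bet using the more likely value of that password. Its expected penalty tends to $0$. Since $R_A\to0$ and $\Phi_B=-\Phi_B$,
$$\mathbb E\bigl[\mathbf 1[\text{Bob works}]\,\phi(o^B)\bigr]\to0\qquad(\phi\in\Phi_B).$$
The same holds with the players exchanged.

Finally, in the profile with independent signs, condition the players' private randomness on $\mathrm{sign}f=+1$ and $\mathrm{sign}\,g=+1$ respectively. This gives protocols over $P$ with vanishing conflict probability in both components. Every test function has mean tending to $0$. Hence $\lambda$ is feasible, a contradiction. ∎

Now let $M$ reject, and fix a weighting and an $\varepsilon$-equilibrium. A bar denotes the weighted expectation over stages. Inspection of the payoffs shows that, for every pair of moves,
$$v_A+v_B\le2Z-\mathbf 1[\text{irregular}].$$
Each player can always quit, so $\bar v_A,\bar v_B\ge-\varepsilon$. Alice can also run her strategy internally while replacing each honest move by the role bet $s=i_A$. This gains at least $\bar Z$, so $\bar Z\le\varepsilon$. Together these facts give
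$$\bar Z\ge-\varepsilon,\qquad\overline{\mathbf 1[\text{irregular}]}\le4\varepsilon,\qquad-\varepsilon\le\bar v_A,\bar v_B\le3\varepsilon.\tag{13}$$

Fix a stage and condition on all earlier keys of both players. The moves at that stage then form a one-shot profile.

By always using key mode, Alice learns all these keys and her string $X'$. She can therefore attain the corresponding $R_A$ at every stage and every key history, using a single deviation. By (13) and the equilibrium condition, $\bar R_A\le4\varepsilon$. Likewise $\bar R_B\le4\varepsilon$, so $\overline{\mathrm{err}}\le12\varepsilon$.

Corollary 7 and Lemma 8 now give
$$\tau\bar a\le\varepsilon+12\varepsilon/\tau .$$
Each player is honest with weighted probability at most $\bar a+4\varepsilon$. Combined with (13), this bounds both payoffs in absolute value by $(7+\tau^{-1}+12\tau^{-2})\varepsilon$. The constant depends only on $M$, which proves Theorem 2. ∎
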